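# Neumann's conjecture on the $\bar\mu$-invariant: a counterexample, and a vanishing theorem for links of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neumann conjectured in 1980 that the $\bar\mu$-invariant of plumbed homology spheres is a homology cobordism invariant. We disprove this with an explicit plumbed homology sphere that bounds a smooth homology ball and has $\bar\mu=2$. We also show that the Rokhlin invariant has no integer lift that is both additive under splicing and invariant under homology cobordism. In contrast, $\bar\mu$ does obstruct spin rational homology balls for every negative definite plumbing. In particular, a homology sphere link of a normal surface singularity with $\bar\mu\neq0$ has infinite order in the homology cobordism group.

## 1. Introduction

All manifolds are smooth and oriented. A weighted forest $\Gamma$ determines a plumbing $W_\Gamma$ of disc bundles over spheres. We take the boundary connected sum over the components of $\Gamma$ and put $Y_\Gamma=\partial W_\Gamma$. The vertices form a basis of $H_2(W_\Gamma)$.

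Suppose $Y_\Gamma$ is a rational homology sphere. Its spin structures $\mathfrak s$ correspond to *Wu classes*: characteristic classes $w$ whose coordinates are all $0$ or $1$. The spheres occurring in $w$ are disjoint, and $\mathfrak s$ extends over their complement. The Neumann–Siebenmann invariant [Neu, Sie] is
$$\bar\mu(Y_\Gamma,\mathfrak s)=\tfrac18\big(\sigma(W_\Gamma)-w^2\big).$$
It does not depend on the choice of $\Gamma$. The integral homology spheres of the form $Y_\Gamma$ are exactly the *graph homology spheres* [EN]. On these, $\bar\mu$ is an integer lift of the Rokhlin invariant $\mu$. It changes sign with the orientation and is additive under connected sum and splicing [Sa2, Ch. 7].

This invariant arises naturally in Seiberg–Witten theory on Seifert manifolds, which began with [Ni1] and [MOY]. Using Nicolaescu's eta invariant computations [Ni2], Ruberman and Saveliev [RS] proved that
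$$\tfrac12\eta_{\rm Dir}+\tfrac18\eta_{\rm Sign}=-\bar\mu$$
for Seifert homology spheres. The left side determines the Floer degree of the reducible solution. For a general graph homology sphere, $\bar\mu$ is the sum of these contributions over its Seifert splice components. The basic question is whether this sum keeps its four-dimensional meaning.

**Conjecture** (Neumann [Neu]; see [DS, §1.2]). *Homology cobordant graph homology spheres have the same $\bar\mu$.*

### Previous results

- Fukumoto, Furuta, Ue and Saveliev used the orbifold $10/8$ inequality to show that $\bar\mu$ obstructs homology cobordism to $S^3$ for Seifert spheres and some other plumbings [FF, FFU, Sa1].
- Stipsicz proved $\bar\mu=-d/2$ for links of rational singularities, where $d$ is the Heegaard Floer correction term [Sti].
- Stoffregen identified $-\bar\mu$ with Manolescu's $\beta$ for Seifert spheres [Sto]. Dai and Dai–Manolescu extended homology cobordism invariance to *almost rational* plumbings, that is, negative definite trees that become rational when one weight is lowered [Dai, DM].
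- Dai and Stoffregen proved the conjecture for connected sums of almost rational homology spheres with either orientation [DS].

The last result is the strongest we know of. See [Ue] for a recent discussion.

### New results

Let $\Gamma_0$ be the following tree with 19 vertices. The stars mark its Wu class.

```
   -2*   -3*    -2*   -3*    -2*   -3*
      \ /          \ /          \ /
      -1           -1           -1
       |            |            |
       +--------- -11* ----------+
                    |
           -2* --- -1
                    |
                   -3*
                    |
           -2* --- -2 --- -2 --- -2 --- -2 --- -2
```

**Theorem A.** *The manifold $Y_{\Gamma_0}$ bounds a smooth integral homology ball, and $\bar\mu(Y_{\Gamma_0})=2$. Hence Neumann's conjecture is false. Moreover, every graph homology sphere $Y$ is homology cobordant to graph homology spheres realizing every value of $\bar\mu$ congruent to $\mu(Y)$ modulo $2$.*

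No other choice of contributions from the Seifert pieces repairs the conjecture.

**Theorem B.** *Let $\phi$ be an invariant of graph homology spheres with values in an abelian group. Suppose that $\phi$ is additive under splicing and vanishes on boundaries of homology balls. Then $2\phi(\Sigma(2,3,19))=0$. Since $\mu(\Sigma(2,3,19))=1$, the Rokhlin invariant has no splice-additive, homology cobordism invariant lift to $\mathbb Z$, or even to $\mathbb Z/4$.*

For links of singularities, $\bar\mu$ remains an obstruction, with no restriction on the graph. Let $\alpha\ge\beta\ge\gamma$ be the correction terms of Pin(2)-monopole Floer homology [Lin1].

**Theorem C.** *Let $\Gamma$ be any negative definite forest, and let $\mathfrak s$ be a spin structure on $Y=Y_\Gamma$. Then*
$$\bar\mu(Y,\mathfrak s)=-\tfrac12d(Y,\mathfrak s)\qquad\text{or}\qquad\gamma(Y,\mathfrak s)<\tfrac12d(Y,\mathfrak s).$$
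*If $\bar\mu(Y,\mathfrak s)\neq0$, then no connected sum of $k\geq1$ copies of $(Y,\mathfrak s)$ bounds a spin rational homology ball.*

In particular, an integral homology sphere link of a normal surface singularity has infinite order in the homology cobordism group whenever $\bar\mu\ne0$. This includes every such link with Rokhlin invariant one.

The intersection form of $\Gamma_0$ has exactly one positive eigenvalue, so the definiteness hypothesis is sharp. We do not decide whether two homology cobordant singularity links must have the same $\bar\mu$.

The three proofs are independent, and only the last uses Floer theory.

## 2. Proof of Theorem A

We realize $\Gamma_0$ by curves that form a basis of the second homology of a rational surface. We start from the classical four-cuspidal quintic [Nam] and apply the cycle-cutting construction of homology planes due to tom Dieck and Petrie [tDP]. All the facts we need are checked directly.

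### The curve

Let $C\subset\mathbb{CP}^2$ be the image of
$$t\longmapsto[x:y:z]=[\,t:t^3-1:t^5+2t^2\,],\qquad t\in\mathbb{CP}^1,$$
and let $H=\{x=0\}$. Only $t=0$ and $t=\infty$ map to $H$, and their images are distinct. In the chart $x=1$ the curve is
$$u=t^2-t^{-1},\qquad v=t^4+2t.$$

The parametrization is injective. Suppose that $t_1\ne t_2$ in $\mathbb C^*$ have the same image, and put $e=t_1+t_2$ and $p=t_1t_2$. Then $ep=-1$ and $e(e^2-2p)+2=0$, so $e^3=-4$. Hence $e(t_1-t_2)^2=e^3-4ep=0$, a contradiction. Thus $C$ has degree $5$.

We have $u'=(2t^3+1)/t^2$ and $v'=2t^2u'$. So $C\setminus H$ is singular exactly at the three roots of $2t^3+1$. At each root, $u'$ has a simple zero and $v'/u'$ has nonzero derivative. These three points are therefore ordinary cusps.

At $t=0$, the curve is smooth and transverse to $H$.

Near $t=\infty$, put $s=1/t$ and use the coordinates
$$\eta=\frac yz=\frac{s^2-s^5}{1+2s^3},\qquad \xi=\frac xz=\frac{s^4}{1+2s^3}.$$
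Along $C$ we have
$$\zeta:=\xi/\eta^2=1+4s^3+O(s^6).\tag{1}$$

### The blow-ups

Curves keep their names under strict transform. Initially $C^2=25$ and $H^2=1$.

**Step 1.** Blow up twice at the point $t=\infty$ of $C$, creating curves $E_1$ and $E_2$. Both centres lie on $H$ and have multiplicity $2$ on $C$. Now
$$C^2=17,\qquad H^2=-1,\qquad E_1^2=-2,\qquad E_2^2=-1.$$
In the chart $(\eta,\zeta)$ we have $E_2=\{\eta=0\}$. The curves $H$, $C$, $E_1$ meet $E_2$ at $\zeta=0,1,\infty$ respectively. By (1), $C$ now has a fourth ordinary cusp, whose tangent line is transverse to $E_2$.

**Step 2.** Resolve each of the four cusps by the usual three blow-ups. These have multiplicities $2,1,1$ on $C$. The $i$-th cusp yields a $(-1)$-curve $G_i$ that meets $C$, a $(-2)$-curve $R_i$, and a $(-3)$-curve $S_i$. At the fourth cusp, only the first centre lies on $E_2$. So $E_2$ meets $S_4$, and
$$E_2^2=-2,\qquad C^2=17-4\cdot6=-7.$$

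**Step 3.** Blow up four times at the point $t=0$ of $C$. This replaces the remaining point of $H\cap C$ by a chain
$$H-F_1-F_2-F_3-F_4-C.$$
The curves $H,F_1,F_2,F_3$ have square $-2$, while $F_4^2=-1$ and $C^2=-11$.

We have made 18 blow-ups, so the resulting surface $X$ has $b_2=19$ and signature $-17$. Let $D$ be the union of all the named curves except $F_4$. It consists of 19 smooth rational curves with normal crossings, and its weighted dual graph is $\Gamma_0$. The bottom row of the picture is $E_1,E_2,H,F_1,F_2,F_3$. A regular neighbourhood $N$ of $D$ is $W_{\Gamma_0}$.

### The homology ball

The group $H_2(X)\cong\mathbb Z^{19}$ is generated by $F_4$ and the components of $D$. The total transform of $C$ is homologous to five times the total transform of $H$. The curve $F_4$ has multiplicity $4$ in the former and multiplicity $1$ in the latter. Its coefficient in this relation is therefore $4-5=-1$.

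It follows that the 19 components of $D$ generate $H_2(X)$, so they form a basis. Thus $H^j(X)\to H^j(N)$ is an isomorphism for $j\le3$. For $B=X\setminus\operatorname{int}N$, duality and excision give
$$H_k(B)\cong H^{4-k}(X,N)=0\qquad(k>0).$$
So $B$ is an integral homology ball, with $\partial B=-Y_{\Gamma_0}$. Also $\sigma(N)=\sigma(X)=-17$.

### The invariant

Put
$$w=C+E_1+\sum_{i=1}^4(R_i+S_i).$$
Its components are pairwise disjoint, so $w\cdot V=V^2$ for each component $V$. For the other vertices,
$$w\cdot G_i=3,\qquad w\cdot E_2=2,\qquad w\cdot H=w\cdot F_1=w\cdot F_2=w\cdot F_3=0.$$
These numbers have the same parities as the corresponding weights. Hence $w$ is the Wu class. Since $w^2=-11-2-4\cdot5=-33$, we obtain
$$\bar\mu(Y_{\Gamma_0})=\frac{-17+33}{8}=2.$$
The last assertion of Theorem A follows by taking connected sums with copies of $\pm Y_{\Gamma_0}$. ∎

## 3. Proof of Theorem B

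Suppose a torus divides a homology sphere $Y$ into graph manifolds $M_1$ and $M_2$. Each $M_i$ is a homology solid torus, with a homological longitude $l_i$. Then $Y$ is a *splice* of the Dehn fillings $M_1(l_2)$ and $M_2(l_1)$, and splice additivity means
$$\phi(Y)=\phi(M_1(l_2))+\phi(M_2(l_1)).$$
Graph manifolds may be reducible, so the class is closed under Dehn filling. A *graph link* is a link in $S^3$ whose exterior is a graph manifold.

For a graph knot $K$, define
$$f(K)=\phi\big(S^3_{-1/3}(K)\big).$$
Cutting along a swallow-follow torus exhibits $S^3_{1/n}(K\#K')$ as a splice of $S^3_{1/n}(K)$ and $S^3_{1/n}(K')$. Therefore
$$f(K\#K')=f(K)+f(K').\tag{2}$$

The next lemma is an analogue of Robertello's property of the Arf invariant [Ro].

**Lemma 3.1.** *Let $L=L_1\cup L_2$ be an oriented graph link with linking number $\ell\in\{2,4\}$. Suppose a graph knot $K$ is joined to $L$ by an oriented pair of pants $P\subset S^3\times I$. Then $f(K)$ depends only on $L$.*

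*Proof.* Put $\epsilon=\ell-3=\pm1$. Let $(m_i,\lambda_i)$ be the meridian and Seifert longitude on the boundary torus $T_i$ of $L_i$. Let $(m,\lambda)$ be those of $K$.

Let $X$ be the exterior of $P$. The Thom isomorphism gives $H_k(S^3\times I,X)\cong H_{k-2}(P)$. The sequence of the pair then gives
$$H_1(X)=\mathbb Z\,m,\qquad H_2(X)\cong H_1(P)/[K]\cong\mathbb Z,\qquad H_3(X)=0.$$
The torus $T_1$ generates $H_2(X)$.

Frame $P$ so that push-offs of its loops are null-homologous in $X$. This framing restricts to $\lambda$ on $K$ and to $c_i=\lambda_i-\ell m_i$ on $L_i$. Thus
$$\partial X=E(K)\cup(P\times S^1)\cup E(L),$$
where $E(\cdot)$ denotes the exterior. The gluing maps do not depend on the embedding of $P$.

The slope $c=\lambda_1-3m_1$ on $T_1$ represents $\epsilon m$, a generator of $H_1(X)$. Let $V$ be a solid torus with boundary $T_1$ and meridian $c$. Attach $V\times I$ to $X$ along a collar $T_1\times I\subset\partial X$, and call the result $B$. The maps
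$$H_k(T_1)\to H_k(X)\oplus H_k(V),\qquad k=1,2,$$
are isomorphisms. By Mayer–Vietoris, $B$ is a homology ball.

The boundary of $B$ is obtained by cutting $\partial X$ along $T_1$ and filling both new tori along $c$. With a suitable orientation of $B$,
$$\partial B=E(K)\cup M,\qquad M=(P\times S^1)(c)\ \cup_{T_2}\ E(L)(c).$$
Here $M$ is a graph manifold and a homology solid torus. Both $M$ and the curves $m,\lambda\subset\partial M$ depend only on $L$.

We find the longitude of $M$. Regard $m_1$ as a curve in $E(L)$, and $c_1$ as a curve in $P\times S^1$. In $H_1(M)$ we have $m_2=m$. The two fillings give $c_1=-\epsilon m$ and $3m_1=\ell m$. Also $c_2=\ell(m_1-m)$ and $\lambda=c_1+c_2$. Hence
$$3\lambda=-3\epsilon m+\ell(\ell-3)m=\epsilon(\ell-3)m=m.$$
So the longitude of $M$ is $m-3\lambda$, and $\partial B$ is a splice of $S^3_{-1/3}(K)$ and $M(\lambda)$. Since $\phi(\partial B)=0$, we get $f(K)=-\phi(M(\lambda))$. ∎

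We apply the lemma to three links. Write $\Delta^2=(\sigma_1\sigma_2)^3=(\sigma_1\sigma_2^2)^2$ for the central full twist in the three-strand braid group. For $k>0$ and odd $j$, the closure of $\Delta^{2k}\sigma_1^j$ is the torus link $T_{2,2k}$ with one component cabled. It is a two-component graph link with linking number $2k$. Inserting one braid generator or its inverse is an oriented band move. A band move between a knot and a two-component link gives a pair of pants.

**First link.** The link $T_{2,4}$ is one band move from both $T_{2,3}$ and $T_{2,5}$. Thus
$$f(T_{2,3})=f(T_{2,5}).\tag{3}$$

**Second link.** Take the closure of $\Delta^2\sigma_1$. The braid relation gives
$$\Delta^2\sigma_2^{-1}\sigma_1=\sigma_1^2\sigma_2\sigma_1^3,\qquad \Delta^2\sigma_1\sigma_2=(\sigma_1\sigma_2)^4.$$
These braids close to $T_{2,5}$ and $T_{3,4}$. Thus
$$f(T_{2,5})=f(T_{3,4}).\tag{4}$$

**Third link.** Let $L$ be the closure of $\Delta^4\sigma_1^{-3}$. Both $\sigma_2\sigma_1^3$ and $\sigma_2^3\sigma_1$ are conjugate to $\sigma_1^2\sigma_2\sigma_1=(\sigma_1\sigma_2)^2$.

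The first conjugacy shows that $\Delta^4\sigma_1^{-3}\sigma_2^{-1}$ is conjugate to $(\sigma_1\sigma_2)^4$. So $L$ is one band move from $T_{3,4}$.

The second shows that $(\sigma_2^3\sigma_1)^3=\Delta^4$, and hence
$$\Delta^4\sigma_1^{-3}=\sigma_2^3\cdot(\sigma_1\sigma_2^3\sigma_1^{-1})\cdot(\sigma_1^2\sigma_2^3\sigma_1^{-2}).$$
This factorization is the braid monodromy of a singular braided surface in $D^2\times D^2$ with boundary $L$. The surface is a three-fold cover of the disc with three simple branch points, at each of which it is a cone on $T_{2,3}$. The three transpositions generate the symmetric group, so the surface is connected. Its Euler characteristic is $0$, so it is an annulus.

Remove a regular neighbourhood of an arc on the annulus passing through the three singular points. What remains is a pair of pants in $S^3\times I$ from $T_{2,3}\#T_{2,3}\#T_{2,3}$ to $L$. By Lemma 3.1 and (2),
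$$f(T_{3,4})=3f(T_{2,3}).\tag{5}$$

Equations (3), (4) and (5) give $2f(T_{2,3})=0$. Finally, $S^3_{-1/3}(T_{2,3})=\Sigma(2,3,19)$. ∎

## 4. Proof of Theorem C

We first bound the degrees in which the Floer homology of a negative definite plumbing can be nonzero. We then apply this bound to the graph with one well-chosen vertex deleted.

### 4.1 Notation and cited results

Coefficients are in $\mathbb F_2$. We normalize $HF^-(S^3)$ to have top degree $0$, so that $d$ is the top degree of a non-torsion element of $HF^-$.

Let $\Gamma$ be a negative definite forest with $n$ vertices, and let $w$ be the Wu class of $\mathfrak s$. The first Chern classes of the spin$^c$ structures on $W_\Gamma$ that extend $\mathfrak s$ form the set
$$\mathcal K=w+2H_2(W_\Gamma)\subset\mathbb Z^n.$$
Write $\kappa=\sum_v\kappa_v\,v$ for $\kappa\in\mathcal K$, and define
$$q(\kappa)=\frac{\kappa^2+n}{4},\qquad q_{\max}=\max_{\mathcal K}q,\qquad \chi(\kappa)=\frac{q_{\max}-q(\kappa)}2.$$
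The function $\chi$ takes nonnegative integer values, and $q(w)=-2\bar\mu(Y_\Gamma,\mathfrak s)$.

For a set $J$ of vertices, put $e_J=\sum_{v\in J}v$. Let $[\kappa,J]$ be the cube with corners $\kappa-2e_I$, for $I\subset J$. Let $\mathcal S_j$ be the finite complex of cubes whose corners all satisfy $\chi\le j$. Némethi's lattice homology [Né], in the conventions of [OSS, §3], is
$$\bigoplus_{i,j\ge0}H_i(\mathcal S_j),\qquad\text{with $H_i(\mathcal S_j)$ in Maslov degree }q_{\max}-2j+i.$$

We use the following results.

**(F1)** For a tree $\Gamma$, there is a spectral sequence from lattice homology to $HF^-(Y_\Gamma,\mathfrak s)$ that respects the absolute Maslov grading [OSS, Theorem 1.1].

**(F2)** We have $q_{\max}\le d(Y_\Gamma,\mathfrak s)$ [OS, Theorem 9.6].

**(F3)** For a rational homology sphere, $\check{HM}_k(-Y,\mathfrak s)\cong HF^+_k(-Y,\mathfrak s)\cong HF^-_{-k}(Y,\mathfrak s)^*$. The first isomorphism is the equivalence of monopole and Heegaard Floer homology, due to Kutluhan–Lee–Taubes [KLT] and to Colin–Ghiggini–Honda and Taubes. For absolute gradings see [Ra] and the discussion in [LRS]. The second isomorphism is duality.

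**(F4)** Pin(2)-monopole Floer homology has an operator $Q$ with $Q^3=0$ and an exact Gysin sequence
$$\check{HM}_k\to\check{HS}_k\xrightarrow{Q}\check{HS}_{k-1}.$$
The group $\check{HS}(Y,\mathfrak s)$ is nonzero in degree $2\beta(Y,\mathfrak s)+1$, and $\beta(-Y,\mathfrak s)=-\beta(Y,\mathfrak s)$ [Lin1, Lin2].

**(F5)** Suppose there is a spin cobordism with $b^+=1$ and $b^-=0$ from $(Y_0,\mathfrak s_0)$ to $(Y_1,\mathfrak s_1)$, both rational homology spheres. Then $\beta(Y_1,\mathfrak s_1)\ge\gamma(Y_0,\mathfrak s_0)-\frac18$ [Lin2, Theorem 5].

**(F6)** Both $d$ and $\gamma$ vanish on the boundary of a spin rational homology ball [OS, Lin1].

### 4.2 A vanishing theorem

**Lemma 4.1.** *$H_i(\mathcal S_j)=0$ for $i>2j$.*

*Proof.* The cellular differential is
$$\partial[\kappa,J]=\sum_{v\in J}\big([\kappa,J-v]+[\kappa-2v,J-v]\big).$$
Filter the complex by $\sum_v\kappa_v$. The associated graded complex is a direct sum of complexes $C_\kappa$. Here $C_\kappa$ is spanned by the sets $J$ with $[\kappa,J]\subset\mathcal S_j$, and its differential is $J\mapsto\sum_{v\in J}(J-v)$. It suffices to show that $H_i(C_\kappa)=0$ for $i>2j$.

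Put $a_v=\chi(\kappa-2v)-\chi(\kappa)$. Expanding the quadratic form gives
$$\chi(\kappa-2e_I)=\chi(\kappa)+\sum_{v\in I}a_v-\#\{\text{edges of }\Gamma\text{ with both ends in }I\}.\tag{6}$$

Suppose some $a_v\le0$. By (6), adding $v$ to $I$ never increases $\chi(\kappa-2e_I)$. So the family of sets spanning $C_\kappa$ is closed under adding $v$. Adding $v$ then defines a contracting homotopy, and $C_\kappa$ is acyclic.

Otherwise every $a_v\ge1$. Let $J$ be a generator of $C_\kappa$. A forest is bipartite, so $J$ contains a set $I$ of pairwise non-adjacent vertices with $|I|\ge|J|/2$. By (6),
$$j\ge\chi(\kappa-2e_I)\ge|I|\ge|J|/2.$$
Thus $C_\kappa$ has no generators in degrees above $2j$. ∎

**Proposition 4.2.** *For every negative definite forest, $HF^-_k(Y_\Gamma,\mathfrak s)=0$ for $k>q_{\max}$. Moreover,*
$$d(Y_\Gamma,\mathfrak s)=q_{\max},\qquad 2\beta(Y_\Gamma,\mathfrak s)\le q_{\max}+1.$$

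*Proof.* For a tree, the vanishing follows from Lemma 4.1 and (F1). The complex $CF^-$ of each tree then has a free model with all generators in degrees at most its $q_{\max}$. Since $q_{\max}$ is additive over components, the Künneth formula gives the vanishing for forests. It follows that $d\le q_{\max}$, and (F2) gives equality.

By (F3), $\check{HM}_k(-Y_\Gamma,\mathfrak s)=0$ for $k<-q_{\max}$. By (F4), $Q$ is injective on $\check{HS}_k(-Y_\Gamma,\mathfrak s)$ for all such $k$. Since $Q^3=0$, these groups vanish. Therefore
$$1-2\beta(Y_\Gamma,\mathfrak s)=2\beta(-Y_\Gamma,\mathfrak s)+1\ge-q_{\max}.\qquad∎$$

The formula $d=q_{\max}$ was conjectured by Némethi and is also proved in [Kh]. The vanishing statement says that all these manifolds are $h$-negative in the sense of [LRS].

### 4.3 Choosing the vertex

Call $\kappa\in\mathcal K$ a *maximizer* if $q(\kappa)=q_{\max}$.

**Lemma 4.3.** *Suppose $w$ is not a maximizer. After at most one blow-up of $\Gamma$, there is a vertex $v$ with $w_v=0$ such that $\kappa_v\ne0$ for every maximizer $\kappa$.*

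*Proof.* We use a standard inequality from the theory of lattice cohomology. For $x,y\in\mathcal K$, let $x\wedge y$ and $x\vee y$ be their coordinatewise minimum and maximum. Both lie in $\mathcal K$. The vectors $a=x-x\wedge y$ and $b=y-x\wedge y$ are nonnegative and have disjoint supports. Hence
$$(x\vee y)^2+(x\wedge y)^2-x^2-y^2=2\,a\cdot b\ge0.$$
So the finite set of maximizers is closed under $\wedge$ and $\vee$. It is also closed under negation. Therefore
$$\kappa^0=\bigwedge_{\kappa\text{ a maximizer}}\big(\kappa\vee(-\kappa)\big)$$
is a maximizer, and it satisfies $0\le\kappa^0_u\le|\kappa_u|$ for every maximizer $\kappa$ and every vertex $u$.

The only element of $\mathcal K$ with all coordinates in $\{0,1\}$ is $w$. Since $\kappa^0\ne w$, some vertex $u$ has $\kappa^0_u\ge2$. If $w_u=0$, take $v=u$.

If $w_u=1$, then by parity $|\kappa_u|\ge3$ for every maximizer. Blow up a generic point of the sphere $u$. This adds an orthogonal class $e$ of square $-1$, and replaces the vertex $u$ by the two vertices $u-e$ and $e$. The spin boundary and $q_{\max}$ do not change.

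In the new vertex basis, the class $\kappa+re$ has $e$-coordinate $\kappa_u+r$. The new Wu class is $w-e$, whose $e$-coordinate is $0$. The new maximizers are the classes $\kappa\pm e$ with $\kappa$ an old maximizer. Their $e$-coordinates $\kappa_u\pm1$ are nonzero. Take $v=e$. ∎

### 4.4 Conclusion of the proof

If $w$ is a maximizer, then Proposition 4.2 gives $d=q(w)=-2\bar\mu$.

Otherwise, choose $v$ as in Lemma 4.3, blowing up $\Gamma$ if necessary. Put $\Gamma'=\Gamma-v$ and $Y'=Y_{\Gamma'}$. Since $w_v=0$, the class $w$ is also a Wu class of $\Gamma'$. Let $\mathfrak s'$ be the corresponding spin structure, and use primes for the data of $(\Gamma',\mathfrak s')$. Then
$$\mathcal K'=\{\kappa\in\mathcal K:\kappa_v=0\},\qquad q'=q-\tfrac14.$$
The set $\mathcal K'$ contains no maximizer of $q$, and the values of $q$ differ by even integers. So
$$q'_{\max}\le q_{\max}-\tfrac94.\tag{7}$$

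The two-handle corresponding to $v$ gives a negative definite cobordism from $Y'$ to $Y$ with $b_2=1$. It is disjoint from the spheres of $w$, so it is a spin cobordism from $(Y',\mathfrak s')$ to $(Y,\mathfrak s)$. With its orientation reversed, it is a spin cobordism from $(Y,\mathfrak s)$ to $(Y',\mathfrak s')$ with $b^+=1$ and $b^-=0$.

Now apply (F5), then Proposition 4.2 for $\Gamma'$, then (7):
$$2\gamma(Y,\mathfrak s)\le2\beta(Y',\mathfrak s')+\tfrac14\le q'_{\max}+\tfrac54\le q_{\max}-1<d(Y,\mathfrak s).$$
This proves the first assertion of Theorem C.

Finally, suppose that $\#^k(Y,\mathfrak s)$ bounds a spin rational homology ball. This manifold is plumbed along $k$ disjoint copies of $\Gamma$, and it has $\gamma=d=0$ by (F6). The first assertion then gives $k\,\bar\mu(Y,\mathfrak s)=0$. ∎
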